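\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{The number of finite covers of the Borromean rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

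\begin{abstract}
We prove that the fundamental group of the Borromean rings complement has asymptotically $3n \cdot n!$ subgroups of index $n$. This appears to be the first hyperbolic $3$--manifold of finite volume whose subgroup growth is known. We also find the factorial growth rate for every hyperbolic flat fully augmented link. As applications, we describe the random covers of the Borromean rings, and obtain asymptotic formulas for infinitely many incommensurable cocompact lattices.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic manifold of finite volume has only finitely many covers of each degree, and it is a basic problem to count them. In dimension $3$, the work of Cooper, Long, and Reid \cite{clr} and of Agol \cite{agol} shows that some finite index subgroup of the fundamental group maps onto a non-abelian free group. It follows that the number of covers of degree at most $n$ eventually lies between $(n!)^{\alpha}$ and $(n!)^{\beta}$, for some positive constants $\alpha$ and $\beta$.

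In dimension $2$, the problem has been solved. Asymptotic formulas for free groups go back to Hall, Dixon, and Newman \cite{dixon, hall, newman}. M\"uller and Puchta treated surface groups \cite{muller-puchta}, and Liebeck and Shalev treated Fuchsian groups \cite{liebeck-shalev}. Estimates of this kind allowed Belolipetsky, Gelander, Lubotzky, and Shalev to count arithmetic surfaces \cite{bgls}. There are also formulas for certain Seifert fibered $3$--manifolds, including circle bundles \cite{liskovets-mednykh} and torus knot complements \cite{baker-petri}. Baik, Petri, and Raimbault have found the correct power of $n!$ for right-angled Artin groups and some right-angled Coxeter groups \cite{bpr}. To our knowledge, not even this power has been found for any hyperbolic $3$--manifold of finite volume. See \cite{bpr, baker-petri} for discussions of the problem.

In this paper, we give an asymptotic formula for the number of covers of the Borromean rings complement. We also determine the correct power of $n!$ for an infinite family of hyperbolic link complements. The formula for the Borromean rings has a structural explanation: almost every cover of large degree comes from deleting one of the three rings.

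\subsection{Subgroup growth}
Connected covers with a chosen basepoint correspond to subgroups of the fundamental group, so we work with the following quantity.

\begin{definition}
For a finitely generated group $G$, let $s_n(G)$ be the number of subgroups of index $n$. The \emph{factorial growth rate} of $G$ is
\[ \lim_{n \to \infty} \frac{\log s_n(G)}{\log n!}, \]
provided that the limit exists.
\end{definition}

Throughout the paper, $M$ is the complement of the Borromean rings in $S^3$, and $\Gamma = \pi_1(M)$. The manifold $M$ is hyperbolic, and is built from two regular ideal octahedra \cite{thurston}. Let $a,b,c$ be meridians of the three rings, and let $N_a, N_b, N_c$ be their normal closures. Any two of the rings form an unlink, so the quotient of $\Gamma$ by each of these subgroups is the free group $F_2$.

\begin{theorem}\label{Thm:main}
The group $\Gamma$ of the Borromean rings satisfies
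\[ s_n(\Gamma) \: = \: 3 n \cdot n! \left( 1 - \frac{1}{n} + O\Big(\frac{1}{n^2}\Big) \right). \]
Furthermore, the proportion of index $n$ subgroups that contain none of $N_a, N_b, N_c$ is $O(1/n^2)$.
\end{theorem}

The Borromean rings are the simplest of the \emph{flat fully augmented links}. Such a link consists of disjoint circles in the projection plane, together with \emph{crossing circles} that each encircle two strands. See Definition~\ref{Def:fal}. The whole family obeys a coarser estimate, whose proof is much shorter.

\begin{theorem}\label{Thm:fal}
Let $L$ be a hyperbolic flat fully augmented link with $k$ crossing circles, and let $G = \pi_1(S^3 \setminus L)$. Then, as $n \to \infty$,
\[ (1-o(1)) \, n \, (n!)^{k-1} \: \leq \: s_n(G) \: \leq \: e^{3k \sqrt{n}} \, n \, (n!)^{k-1}. \]
In particular, the factorial growth rate of $G$ exists and equals $k-1$.
\end{theorem}

These links include the minimally twisted chain links with $2k \geq 6$ components, whose complements lie in infinitely many commensurability classes \cite{mmt}.

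Both theorems rely on the commuting elements supplied by cusps, and on a surjection to a non-abelian free group. We do not determine the growth rate of any knot complement or any closed manifold.

\subsection{Random covers and lattices}
An asymptotic count makes it possible to say what a typical cover looks like. Magee and Puder proved that random covers of a closed hyperbolic surface converge to $\HH^2$ in the sense of Benjamini and Schramm \cite{magee-puder}. This means that the injectivity radius is large at most points; see \cite{abbgnrs}. Baker and Petri showed that random covers of a torus knot complement do not converge to the universal cover, because of the center of the knot group \cite{baker-petri}. Although $\Gamma$ has no center, Theorem~\ref{Thm:main} implies that convergence fails for $M$ as well.

\begin{corollary}\label{Cor:random}
Let $H_n$ be a uniformly random subgroup of index $n$ in $\Gamma$, and let $M_n$ be the corresponding cover of $M$. Then $b_1(M_n) > n$ with probability $1 - O(1/n^2)$. The law of $H_n$ converges to the uniform measure on $\{N_a, N_b, N_c\}$. In particular, $M_n$ does not converge to $\HH^3$ in the sense of Benjamini and Schramm.
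\end{corollary}

The count also survives certain orbifold Dehn fillings.

\begin{corollary}\label{Cor:lattices}
There are infinitely many pairwise incommensurable cocompact lattices $\Lambda \subset \Isom^+(\HH^3)$ such that $s_n(\Lambda) \sim n \cdot n!$.
\end{corollary}

\subsection{Organization}
In Section~\ref{Sec:fal}, we recall how subgroups are counted by permutation representations, and prove Theorem~\ref{Thm:fal}. In Section~\ref{Sec:reduction}, we translate Theorem~\ref{Thm:main} into a statement about triples of permutations: in almost every triple that satisfies the Borromean relations, one entry is the identity.

The proof of this statement has two cases. Section~\ref{Sec:small} treats triples in which some permutation moves only a small fraction of the points. Here, the relations force an unusually dense subgraph in a Schreier graph. Section~\ref{Sec:large} treats the remaining triples. We use concentration of measure to show that their Schreier graphs may be assumed to be locally trees, and then encode each such triple by substantially less data than a pair of permutations.

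The two corollaries are proved in Section~\ref{Sec:applications}.

\section{Augmented links}\label{Sec:fal}

This section proves Theorem~\ref{Thm:fal}. The underlying principle is that a commuting pair of permutations is hardly more expensive to specify than a single permutation. The same principle governs the subgroup growth of right-angled Artin groups \cite{bpr}.

The symmetric group $S_n$ acts on the left on $X = \{1, \ldots, n\}$. Let $t_n(G)$ be the number of homomorphisms $G \to S_n$ with transitive image. Taking the stabilizer of the point $1$ gives
\begin{equation}\label{Eqn:hall}
s_n(G) = t_n(G) / (n-1)! \, .
\end{equation}
See \cite[Chapter 1]{lubotzky-segal}. Dixon \cite{dixon} proved that
\begin{equation}\label{Eqn:dixon}
t_n(F_2) = (n!)^2 \left( 1 - 1/n + O(1/n^2) \right).
\end{equation}
Consequently, $s_n(F_k) \sim n \, (n!)^{k-1}$ for every $k \geq 2$.

Let $Z(g)$ denote the centralizer of $g \in S_n$, and let $p(n)$ be the number of partitions of $n$. We have $p(n) \leq 2^n$ and $p(n) \leq e^{3 \sqrt{n}}$. Summing over conjugacy classes shows that the number of commuting pairs in $S_n$ is
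\begin{equation}\label{Eqn:commuting}
\sum_{g \in S_n} |Z(g)| = n! \, p(n).
\end{equation}
We will often use the fact that an equation $y g y^{-1} = h$ has either no solutions $y$, or exactly $|Z(g)| = |Z(h)|$ of them.

\begin{definition}\label{Def:fal}
Let $K_1, \ldots, K_r$ be disjoint circles in an equatorial sphere $\Sigma \subset S^3$. Let $e_1, \ldots, e_k$ be disjoint arcs in $\Sigma$, called \emph{chords}, each of which meets $\bigcup K_j$ exactly in its endpoints. Choose disjoint disks $D_i$ perpendicular to $\Sigma$, so that $D_i \cap \Sigma$ is a slight extension of $e_i$. The union $L$ of the circles $K_j$ and the \emph{crossing circles} $C_i = \partial D_i$ is a \emph{flat fully augmented link}.
\end{definition}

The link $L$ is hyperbolic whenever the circles and chords form the $1$--skeleton of a convex polyhedron; see Purcell \cite{purcell}. The Borromean rings arise from the tetrahedron, with $r = 1$ and $k = 2$.

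The upper halves of the disks $D_i$ cut the part of $S^3 \setminus L$ above $\Sigma$ into a simply connected piece. Thus this part has free fundamental group, with a basis of meridians $x_1, \ldots, x_k$ dual to the half-disks. A curve running just above $K_j$ is represented by a word $w_j$ in this basis, with one letter $x_i^{\pm 1}$ for each endpoint of $e_i$ on $K_j$. If both endpoints of $e_i$ lie on $K_j$, the two letters have opposite exponents, because $K_j$ separates $\Sigma$. We use the same names for the images of these elements in $G = \pi_1(S^3 \setminus L)$.

\begin{lemma}\label{Lem:generators}
There are meridians $c_j$ of $K_j$ with the following properties.
\begin{enumerate}
\item\label{Itm:generate} $G$ is generated by the $x_i$ and the $c_j$, and $c_j$ commutes with $w_j$.
\item\label{Itm:longitude} If $e_i$ joins $K_1$ to $K_2$, then $x_i$ commutes with an element
\[ \lambda_i = (g c_1 g^{-1})^{\pm 1} (h c_2 h^{-1})^{\pm 1}, \quad \mbox{where} \quad g, h \in \langle x_1, \ldots, x_k \rangle. \]
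\item\label{Itm:free} $G$ maps onto $F_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma'$ be a parallel sphere slightly below $\Sigma$. The part of $L$ below $\Sigma'$ is a trivial tangle, so the fundamental group of the part of $S^3 \setminus L$ above $\Sigma'$ maps onto $G$. Up to homotopy, this part is obtained from the part above $\Sigma$ by attaching the peripheral torus of each $K_j$ along the curve $w_j$. This proves \eqref{Itm:generate}.

For \eqref{Itm:longitude}, let $\lambda_i$ be the longitude of $C_i$ that commutes with $x_i$. It bounds the twice-punctured disk $D_i$. Hence it is a product of meridians of $K_1$ and $K_2$, each joined to the basepoint by a path above $\Sigma$. Conclusion \eqref{Itm:free} holds because the crossing circles form an unlink.
\end{proof}

\begin{proposition}\label{Prop:fal}
If $L$ is hyperbolic, then $k \geq 2$ and
\[ |\Hom(G, S_n)| \leq (n! \, p(n))^k. \]
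\end{proposition}

\begin{proof}
First, suppose $r = 1$, and write $w = w_1$. Every letter occurs in $w$ once with each sign. If no two pairs of letters were interleaved, then $w$ would reduce to the empty word. This is impossible, since a longitude of a hyperbolic link is non-trivial. Thus $k \geq 2$, and after renumbering we have
\[ w = A \, y P y^{-1} B, \]
where $y = x_2^{\pm 1}$, the words $A, B, P$ do not involve $x_2$, and $P$ involves $x_1$ exactly once.

To specify a homomorphism, choose the images of the commuting pair $(w, c_1)$ in one of $n! \, p(n)$ ways, and the images of $x_3, \ldots, x_k$ in one of $(n!)^{k-2}$ ways. Once the image of $x_1$ is chosen, the equation $y P y^{-1} = A^{-1} w B^{-1}$ leaves at most $|Z(P)|$ choices for $y$. As $x_1$ runs through $S_n$, so does $P$. By \eqref{Eqn:commuting}, there are at most $n! \, p(n)$ choices for $(x_1, x_2)$, as required.

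Now, suppose $r \geq 2$. Consider the graph whose vertices are the circles $K_j$ and whose edges are the chords. This graph is connected, because $L$ is not split. If some edge $e_i$ separated the graph, there would be a sphere meeting $L$ in two points of $C_i$, with a circle $K_j$ on each side. This cannot happen in a hyperbolic link. Thus we may assume that $e_1$ joins $K_1$ to $K_2$, and that there is a spanning tree $T$ that avoids $e_1$. In particular, $k \geq r$.

Take $K_1$ as the root of $T$. For $j \geq 2$, the word $w_j$ contains exactly one letter corresponding to the edge from $K_j$ toward the root. The other edges of $T$ that appear in $w_j$ lead away from the root. Working inward from the leaves, we see that $\langle x_1, \ldots, x_k \rangle$ is generated by $w_2, \ldots, w_r$ and the $x_i$ with $e_i \notin T$. By Lemma~\ref{Lem:generators}, it follows that $G$ is generated by the subgroups
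\[ \langle x_1, \lambda_1 \rangle, \qquad \langle w_j, c_j \rangle \mbox{ for } j \geq 2, \qquad \langle x_i \rangle \mbox{ for } e_i \notin T, \: i \neq 1. \]
These are $k$ abelian groups, each with at most two generators. The estimate follows from \eqref{Eqn:commuting}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:fal}]
The upper bound follows from Proposition~\ref{Prop:fal} and \eqref{Eqn:hall}. The lower bound holds because Lemma~\ref{Lem:generators} gives $s_n(G) \geq s_n(F_k)$.
\end{proof}

\section{Combinatorial reduction}\label{Sec:reduction}

For the Borromean rings, Theorem~\ref{Thm:fal} determines $s_n(\Gamma)$ up to a factor of $e^{O(\sqrt{n})}$. In this section, we set up the counting problem that will remove this factor.

In the standard six-crossing diagram, each ring consists of two arcs, and passes under both arcs of one other ring. With suitable orientations, the Wirtinger relations are
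\[ a' = c^{-1} a c = (c')^{-1} a c' \]
and their images under the cyclic permutation $a \mapsto b \mapsto c \mapsto a$. Eliminating $a', b', c'$ gives the familiar presentation
\[ \Gamma = \langle a,b,c \mid au = ua, \: bv = vb, \: cw = wc \rangle, \]
where
\[ u = b^{-1} c b c^{-1}, \qquad v = c^{-1} a c a^{-1}, \qquad w = a^{-1} b a b^{-1} \]
are the longitudes of the three rings. It is convenient to rewrite the definitions of $u$ and $v$ as
\begin{equation}\label{Eqn:conjugate}
c b c^{-1} = bu \qquad \mbox{and} \qquad c^{-1} a c = va.
\end{equation}

\begin{definition}
A \emph{solution} is a triple $(a,b,c) \in S_n^3$ that satisfies the relations of $\Gamma$. We write $u,v,w$ for the permutations given by the above words. A solution is \emph{degenerate} if one of $a,b,c$ is the identity.
\end{definition}

The set of solutions has a cyclic symmetry, which permutes $a,b,c$ and permutes $u,v,w$ in the same way. Every triple that contains the identity is a solution. Thus the content of Theorem~\ref{Thm:main} is the following estimate.

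\begin{theorem}\label{Thm:nondegenerate}
The number of non-degenerate solutions is $O\big( (n!)^2 / n^2 \big)$.
\end{theorem}

For $g \in S_n$, let $\Fix g$ be its set of fixed points, and let $\supp g = X \setminus \Fix g$. We will prove Theorem~\ref{Thm:nondegenerate} by sorting the solutions according to the sizes of the supports of $a,b,c$. This division is modeled on the classical proof that random graphs have no symmetries \cite{erdos-renyi}.

The next lemma says that an event which is very rare for a random pair of permutations is also rare among solutions.

\begin{definition}
The \emph{basic pairs} of a solution are $(a,b)$, $(u,b)$, $(a, bu)$, and the six pairs obtained from these by the cyclic symmetry.
\end{definition}

\begin{lemma}\label{Lem:transfer}
Suppose that $E \subset S_n \times S_n$ occupies a proportion at most $\theta$ of every product of two conjugacy classes. Then at most $9 \, \theta \, (n! \, p(n))^2$ solutions have a basic pair in $E$.
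\end{lemma}

\begin{proof}
We claim that a given basic pair takes a given value $(g,h)$ on at most $|Z(g)| \, |Z(h)|$ solutions. If $(a,b)$ is given, there are at most $|Z(a)|$ choices for $u$, and then at most $|Z(b)|$ choices for $c$ by \eqref{Eqn:conjugate}. If $(u,b)$ is given, there are at most $|Z(u)|$ choices for $a$ and at most $|Z(b)|$ choices for $c$. If $(a,bu)$ is given, there are at most $|Z(a)|$ choices for $u$. Each of these determines $b$, and leaves at most $|Z(bu)|$ choices for $c$. This proves the claim.

The product of the conjugacy classes of $g$ and $h$ has $(n!)^2 / (|Z(g)| \, |Z(h)|)$ elements. Summing over the $p(n)^2$ such products and the nine basic pairs completes the proof.
\end{proof}

\section{The case of small support: Counting dense subgraphs}\label{Sec:small}

Fix $\epsilon = 10^{-8}$. In this section, we count the solutions in which $c$ is non-trivial but moves at most $\epsilon n$ points. The relations will force $a$ and $b$ to nearly preserve a small set, which is unlikely.

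Given a solution with $c \neq 1$, define
\[ S = \supp c, \quad U = \supp u, \quad V = \supp v, \quad \Omega = S \cup aS \cup b^{-1}S, \]
as well as
\[ A = \{ x \in \Omega : ax \in \Omega \}, \qquad B = \{ x \in \Omega : bx \in \Omega \}. \]

\begin{lemma}\label{Lem:dense}
Let $m = |\Omega|$. Then $U \subset A$, and
\[ |A| + |B| - m \: \geq \: \max \{ 2, \, m/2 \}. \]
\end{lemma}

\begin{proof}
The support of a product of two permutations contains the symmetric difference of their supports, and is contained in the union. Since $u = (b^{-1} c b) \, c^{-1}$ and $v = c^{-1} (a c a^{-1})$, we obtain
\[ S \,\triangle\, b^{-1}S \: \subset \: U \: \subset \: \Omega \qquad \mbox{and} \qquad S \,\triangle\, aS \: \subset \: V \: \subset \: \Omega. \]
The relations give $aU = U$ and $bV = V$. In particular, $U \subset A$.

We claim that every $x \in \Omega$ is mapped into $\Omega$ by at least three members of the list $a, a^{-1}, b, b^{-1}$. There are four cases.
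\begin{itemize}
\item If $x \in S \cap aS$, then $ax, \, a^{-1}x, \, b^{-1}x \in \Omega$.
\item If $x \in S \setminus aS$, then $x \in V$, hence $ax, \, bx, \, b^{-1}x \in \Omega$.
\item If $x \in aS \setminus S$, then $x \in V$, hence $a^{-1}x, \, bx, \, b^{-1}x \in \Omega$.
\item If $x \in b^{-1}S \setminus S$, then $x \in U$, hence $ax, \, a^{-1}x, \, bx \in \Omega$.
\end{itemize}
Summing over $x$ gives $2(|A| + |B|) \geq 3m$. Since $|A| + |B|$ is an integer, this proves the lemma for $m \geq 3$. If $m = 2$, then $\Omega = S$ is invariant under $a$ and $b$, so $|A| + |B| = 4$.
\end{proof}

\begin{proposition}\label{Prop:small}
The number of solutions with $0 < |\supp c| \leq \epsilon n$ is $O\big( (n!)^2/n^2 \big)$.
\end{proposition}

\begin{proof}
For such a solution, $2 \leq m \leq 3 \epsilon n$. Let $W$ be the union of those cycles of $b$ that are contained in $S$. Then $W \subset B$. For a given $m$, the number of possibilities for the set $\Omega$ and its subsets $S,U,W,A,B$ is at most
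\begin{equation}\label{Eqn:sets}
32^m \binom{n}{m} \: \leq \: 32^m \left( \frac{3n}{m} \right)^{m} = \: 192^m \left( \frac{2m}{n} \right)^{-m}.
\end{equation}
We fix these six sets, and count the solutions that produce them.

The restrictions of $a$ and $u$ to $U$ form a commuting pair. By \eqref{Eqn:commuting}, there are at most $2^m m^{|U|}$ choices for this pair, and each choice determines $u$. There are at most $m^{|A| - |U|}$ ways to extend $a$ over $A$, and at most $(n - |A|)!$ ways to extend it over $X$. Thus the number of choices for $(a,u)$ is at most
\[ 2^m \, m^{|A|} \, (n - |A|)! \, . \]

Now, suppose that $u$ and $b$ are known. Equation \eqref{Eqn:conjugate} says that $c(bx) = bu(cx)$, so the value of $c$ at one point of a cycle of $b$ determines its values on the whole cycle. Since $c$ is the identity outside $S$, it is determined on $X \setminus W$. Therefore, any two choices of $c$ differ by a permutation of $W$ that commutes with $b|_W$. Summing over $b|_W$ by means of \eqref{Eqn:commuting}, and extending $b$ as we extended $a$, we find that the number of choices for $(b,c)$ is at most
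\[ 2^m \, m^{|B|} \, (n - |B|)! \, . \]

For $j \leq n/2$, we have $(n-j)! \leq n! \, (2/n)^j$. Hence our six sets arise from at most $4^m (2m/n)^{|A| + |B|} (n!)^2$ solutions. By \eqref{Eqn:sets} and Lemma~\ref{Lem:dense}, the total number of solutions under consideration is at most
\[ (n!)^2 \sum_{2 \leq m \leq 3 \epsilon n} 768^m \left( \frac{2m}{n} \right)^{\max\{2, \, m/2\}}. \]
The terms with $m = 2,3$ are $O(1/n^2)$. The choice of $\epsilon$ ensures that $768 \sqrt{2m/n} \leq 1/2$, so a term with $m \geq 4$ is at most $768^4 \, (2m/n)^2 \, 2^{4-m}$. Thus the sum is $O(1/n^2)$.
\end{proof}

\section{The case of large support: Concentration and compression}\label{Sec:large}

Call a solution \emph{large} if each of $a,b,c$ moves more than $\epsilon n$ points. This section is devoted to the following estimate, which will finish the proof of Theorem~\ref{Thm:main}.

\begin{proposition}\label{Prop:large}
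There is a constant $\delta > 0$ such that, for all sufficiently large $n$, the number of large solutions is at most $e^{-\delta n} (n!)^2$.
\end{proposition}

The proof is by contradiction, and has three steps.
\begin{enumerate}[1.]
\item By concentration of measure and Lemma~\ref{Lem:transfer}, we may assume that every basic pair looks like a random pair with the same cycle types. See Lemma~\ref{Lem:family}.

\smallskip

\item Under this assumption, multiplication by $u$ destroys a definite fraction of the shortest cycles of $b$. Since $bu$ is conjugate to $b$, there must be very few short cycles. See Lemmas~\ref{Lem:u-moves} and \ref{Lem:long-cycles}.

\smallskip

\item The Schreier graph of $(a,bu)$ is now locally a tree, so we can delete many edges while creating few components. This lets us erase a definite fraction of the data defining a solution, and still recover it. See Lemmas~\ref{Lem:erase} and \ref{Lem:decode}.
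\end{enumerate}
The last step is in the spirit of the rewiring arguments used to bound combinatorial cost \cite{agn, elek}.

\begin{definition}\label{Def:generic}
For $g,h \in S_n$, the \emph{Schreier graph} $\GG(g,h)$ has vertex set $X$, with a $g$--edge $x \to gx$ and an $h$--edge $x \to hx$ for every $x$. Distances in this $4$--valent graph are measured without regard to direction. A \emph{circuit} is an embedded circle, possibly of length $1$ or $2$. It is \emph{mixed} if it contains edges of both kinds. A circuit that is not mixed is a cycle of $g$ or of $h$.

For an integer $R \geq 1$, we say that $(g,h)$ is \emph{$R$--generic} if
\begin{enumerate}
\item\label{Itm:mixed} at most $n/R$ points lie on mixed circuits of length at most $R$, and
\item\label{Itm:independent} for $1 \leq \ell \leq R$, the number $|\Fix g \cap \Fix h^\ell|$ is within $n/R$ of $|\Fix g| \cdot |\Fix h^\ell| / n$.
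\end{enumerate}
\end{definition}

We need the concentration inequality for the symmetric group, which goes back to Maurey \cite{maurey}. Suppose that a real function $\varphi$ on $S_n$ satisfies $|\varphi(\tau \sigma) - \varphi(\sigma)| \leq C$ for all $\sigma$ and all transpositions $\tau$. Then, for uniformly random $\sigma$,
\begin{equation}\label{Eqn:maurey}
\mathbb{P} \big( |\varphi(\sigma) - \mathbb{E} \varphi| \geq t \big) \: \leq \: 2 \exp \left( - \frac{t^2}{2 C^2 n} \right).
\end{equation}
This is Azuma's inequality for the martingale that reveals $\sigma(1), \ldots, \sigma(n)$ in turn.

\begin{lemma}\label{Lem:generic}
For every $R$, there is a constant $\eta > 0$ such that the following holds for all large $n$. In any product of two conjugacy classes of $S_n$, the proportion of pairs that are not $R$--generic is at most $e^{-\eta n}$.
\end{lemma}

\begin{proof}
Genericity is invariant under simultaneous conjugation. Thus we may fix $g$ and take $h = \sigma h_0 \sigma^{-1}$, where $\sigma$ is uniformly random. The quantity $|\Fix g \cap \sigma (\Fix h_0^\ell)|$ has mean $|\Fix g| \cdot |\Fix h^\ell|/n$, and changes by at most $1$ when $\sigma$ is multiplied by a transposition. By \eqref{Eqn:maurey}, condition \eqref{Itm:independent} fails with exponentially small probability.

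Let $\varphi(\sigma)$ be the number of points on mixed circuits of length at most $R$. Multiplying $\sigma$ by a transposition alters at most four edges of the graph, hence changes $\varphi$ by an amount bounded in terms of $R$. By \eqref{Eqn:maurey}, it remains to show that $\mathbb{E} \varphi$ is bounded in terms of $R$.

A mixed circuit of length at most $R$ changes its kind of edge at $2j \leq R$ distinct points $x_1, y_1, \ldots, x_j, y_j$. These points satisfy
\[ y_i = g^{p_i} x_i, \qquad x_{i+1} = h^{q_i} y_i, \qquad 0 < |p_i|, |q_i| \leq R, \]
with indices modulo $j$. There are at most $(2R)^{2j} n^j$ choices for the exponents and the points $x_i$, and these determine the $y_i$. The images of the $2j$ points under $\sigma^{-1}$ form a uniformly random injective tuple. At most $n^j$ tuples are compatible with the equations $x_{i+1} = h^{q_i} y_i$. Thus the expected number of such circuits is at most
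\[ \frac{(2R)^{2j} \, n^{2j}}{n(n-1) \cdots (n-2j+1)}, \]
which is bounded as $n \to \infty$.
\end{proof}

\begin{lemma}\label{Lem:family}
Suppose that Proposition~\ref{Prop:large} is false. Then, along some sequence of values $n \to \infty$, there are sets $\FF_n$ of large solutions with the following properties.
\begin{enumerate}
\item\label{Itm:many} $|\FF_n| \geq e^{-o(n)} (n!)^2$.
\item\label{Itm:types} Each $g \in \{a,b,c,u,v,w\}$ has constant cycle type on $\FF_n$, and the limit $f_\ell(g) = \lim |\Fix g^\ell|/n$ exists for every $\ell \geq 1$.
\item\label{Itm:generic} All basic pairs of all solutions in $\FF_n$ are $R_n$--generic, where $R_n \to \infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By hypothesis, the sets of all large solutions satisfy \eqref{Itm:many} along a sequence. Passing to the most common list of cycle types loses a factor of at most $p(n)^6 = e^{o(n)}$. A further subsequence gives \eqref{Itm:types}. For each fixed $R$, Lemmas~\ref{Lem:transfer} and \ref{Lem:generic} show that at most $9 e^{-\eta n} p(n)^2 (n!)^2$ solutions have a basic pair that is not $R$--generic. For large $n$, this is less than $|\FF_n|/2$. Thus, if $R_n$ grows slowly enough, we achieve \eqref{Itm:generic} by discarding at most half of $\FF_n$.
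\end{proof}

From now on, we assume that these sets $\FF_n$ exist, and consider only solutions that belong to them. All $o(n)$ estimates are uniform over $\FF_n$. For any fixed $R$, only $o(n)$ points of the Schreier graph of a basic pair lie within distance $R$ of a mixed circuit of length at most $R$.

\begin{lemma}\label{Lem:u-moves}
We have $f_1(u) \leq 1 - \epsilon^2$.
\end{lemma}

\begin{proof}
Since $(b,c)$ is a basic pair, at least $\epsilon^2 n - o(n)$ points are moved by both $b$ and $c$. Let $x$ be such a point, and suppose that $bcx = cbx = z$. If $z = x$, then $x \to cx \to x$ is a mixed circuit in $\GG(b,c)$. If $z \neq x$, the walk from $cx$ through $z$ to $bx$ avoids $x$, so the edges $x \to bx$ and $x \to cx$ lie on a circuit of length at most $4$. Either way, $x$ lies on a short mixed circuit.

Thus at least $\epsilon^2 n - o(n)$ points satisfy $bcx \neq cbx$. For each of them, $u(cx) = b^{-1} c b x \neq cx$.
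\end{proof}

\begin{lemma}\label{Lem:long-cycles}
We have $f_\ell(a) = f_\ell(b) = f_\ell(c) = 0$ for every $\ell \geq 1$.
\end{lemma}

\begin{proof}
By the cyclic symmetry, it suffices to consider $b$. Suppose, for a contradiction, that $f_\ell(b) > 0$, and take $\ell$ minimal. Then only $o(n)$ points lie in cycles of $b$ of length less than $\ell$.

Let $x \in \Fix (bu)^\ell$. Discarding $o(n)$ points, we may assume that the ball of radius $2\ell$ about $x$ in $\GG(u,b)$ meets no such cycle of $b$, and no mixed circuit of length at most $2 \ell$. The closed directed walk
\[ x \to ux \to bux \to \cdots \to (bu)^\ell x = x \]
decomposes into directed circuits, none of which is mixed. Hence its $\ell$ edges labeled $b$ make up complete cycles of $b$. By the choice of $x$, they form a single cycle of length $\ell$. This cycle contains $ux$, the start of the first $b$--edge, and $x$, the end of the last one. If $ux \neq x$, the edge $x \to ux$ and an arc of this cycle would form a short mixed circuit. Therefore, $x \in \Fix u \cap \Fix b^\ell$.

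By \eqref{Eqn:conjugate}, $bu$ is conjugate to $b$. Thus
\[ |\Fix b^\ell| \: = \: |\Fix (bu)^\ell| \: \leq \: |\Fix u \cap \Fix b^\ell| + o(n). \]
Since $(u,b)$ is $R_n$--generic, this gives $f_\ell(b) \leq f_1(u) f_\ell(b)$, contradicting Lemma~\ref{Lem:u-moves}.
\end{proof}

We now prepare to encode the solutions in $\FF_n$. Choose, once and for all, a representative of each simultaneous conjugacy class of commuting pairs in $S_n$. Given a solution, let $(\beta, \nu)$ be the representative of $(b,v)$, and choose $\pi \in S_n$ so that
\[ \pi b \pi^{-1} = \beta \qquad \mbox{and} \qquad \pi v \pi^{-1} = \nu. \]
Set $\rho = \pi c^{-1}$. Then \eqref{Eqn:conjugate} becomes
\begin{equation}\label{Eqn:rho}
\rho \, bu = \beta \rho \qquad \mbox{and} \qquad \rho \, a = \nu \, \pi a \pi^{-1} \rho.
\end{equation}
These equations transport the values of $\rho$ along the edges of
\[ \GG = \GG(a, bu). \]
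Crossing a single edge requires only two values of $\pi$, as follows.

\begin{definition}\label{Def:keys}
The \emph{keys} of the edge $y \to buy$ of $\GG$ are the points $x$ and $bx$, where $x = uy$. The \emph{keys} of the edge $y \to ay$ are the points $x$ and $ax$, where $x = c^{-1}y$. For $x \in X$, let $E(x)$ be the set of edges that have $x$ as a key.
\end{definition}

The set $E(x)$ consists of at most two $a$--edges, together with the $bu$--edges
\begin{equation}\label{Eqn:two-edges}
u^{-1} b^{-1} x \to x \qquad \mbox{and} \qquad u^{-1} x \to bx.
\end{equation}

\begin{lemma}\label{Lem:erase}
For large $n$, every solution in $\FF_n$ admits a set $D \subset X$ such that
\begin{enumerate}
\item\label{Itm:size} $|D| \geq \epsilon^2 n / 2000$,
\item\label{Itm:apart} $D \cap bD = \emptyset$, and
\item\label{Itm:components} the graph $\GG'$ obtained from $\GG$ by deleting $E(x)$ for all $x \in D$ has $o(n)$ components.
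\end{enumerate}
\end{lemma}

\begin{proof}
Call a point \emph{good} if it is moved by each of $u$, $b$, and $bub$. A fixed point of $bub$ lies on a closed directed walk of length $3$ in $\GG(u,b)$. This walk contains either a mixed circuit or a cycle of $b$. Thus, by Lemmas~\ref{Lem:u-moves} and \ref{Lem:long-cycles}, there are at least $\epsilon^2 n - o(n)$ good points. If $x$ is good, neither edge in \eqref{Eqn:two-edges} ends where the other begins. In particular, $E(x)$ cannot consist of four distinct edges that share a vertex.

Let $D$ be a maximal set of good points with the property that, for distinct $x, x' \in D$, every endpoint of an edge in $E(x)$ is at distance at least $3$ in $\GG$ from every endpoint of an edge in $E(x')$. The edges in $E(x)$ have at most $8$ endpoints, a ball of radius $2$ has at most $17$ vertices, and the edges at a vertex have at most $8$ keys. Hence each point of $D$ accounts for at most $8 \cdot 17 \cdot 8 = 1088$ good points, which proves \eqref{Itm:size}. Conclusion \eqref{Itm:apart} holds because $E(x)$ and $E(bx)$ share an edge, and $bx \neq x$ for $x \in D$.

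\begin{claim}
The vertex set $K$ of any component of $\GG'$ contains all the vertices of some circuit of $\GG$.
\end{claim}

Suppose not. Then $K$ spans a tree in $\GG$. Since $\GG$ is $4$--valent, exactly $2|K| + 2$ edges join $K$ to its complement, and all of them were deleted. Let $j$ be the number of points $x \in D$ such that an edge of $E(x)$ meets $K$. Then
\[ 2|K| + 2 \leq 4j. \]
If $j = 1$, then $K$ is a single vertex and $E(x)$ consists of four edges at that vertex. We have ruled this out. If $j \geq 2$, then $K$ contains $j$ vertices at pairwise distance at least $3$. Each of them has a neighbor in $K$, so $|K| \geq 2j$. This contradiction proves the claim.

\smallskip

Fix $R$. Since $(a,bu)$ is a basic pair and $bu$ is conjugate to $b$, Lemma~\ref{Lem:long-cycles} implies that only $o(n)$ points lie on circuits of $\GG$ of length at most $R$. By the claim, $\GG'$ has $o(n)$ components with at most $R$ vertices. It has at most $n/R$ other components. As $R$ is arbitrary, \eqref{Itm:components} follows.
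\end{proof}

For each solution in $\FF_n$, fix a set $D$ as above, and a set $Y$ containing one vertex from each component of $\GG'$.

\begin{lemma}\label{Lem:decode}
A solution in $\FF_n$ is determined by the data
\[ (a,u), \qquad (\beta,\nu), \qquad D, \qquad \pi|_{X \setminus D}, \qquad Y, \qquad \rho|_Y. \]
\end{lemma}

\begin{proof}
The data allow us to evaluate $\pi$ on $X \setminus D$, and $\pi^{-1}$ on $\pi(X \setminus D)$. Both keys of any edge of $\GG'$ lie in $X \setminus D$. We check that if one endpoint of such an edge and its image under $\rho$ are known, then so are the other endpoint and its image.

For an edge $y \to y' = buy$, equation \eqref{Eqn:rho} gives
\[ y' = \pi^{-1} \beta \pi (uy) \qquad \mbox{and} \qquad \rho(y') = \beta \rho(y). \]
These formulas use the values of $\pi$ only at the keys $uy$ and $buy$. For an edge $y \to y' = ay$, we have
\[ \rho(y') = \nu \pi a \pi^{-1} \rho(y). \]
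Since $\pi^{-1} \rho = c^{-1}$, this formula uses the values of $\pi$ only at the keys $c^{-1}y$ and $a c^{-1} y$. In both cases, the formulas can be inverted using the same two values of $\pi$.

These formulas are valid at every point $y$. Thus, starting from $Y$ and applying them whenever the required values of $\pi$ are available, we recover $\rho$ on all of $X$. By \eqref{Eqn:rho}, this determines $b = \rho^{-1} \beta \rho \, u^{-1}$. For $x \in D$, we have $bx \notin D$, so we also recover $\pi(x) = \beta^{-1} \pi(bx)$. Finally, $c = \rho^{-1} \pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:large}]
Suppose the proposition is false, and let $\FF_n$ be as in Lemma~\ref{Lem:family}. We count the possibilities for the data of Lemma~\ref{Lem:decode}.

There are $n! \, p(n) \leq 2^n n^n$ choices for $(a,u)$. The pair $(\beta,\nu)$ is determined by an isomorphism class of $\ZZ^2$--sets of size $n$. There are at most $2^n$ ordered lists of orbit sizes, and $\ZZ^2$ has $\sum_{d \mid m} d \leq 2^m$ subgroups of index $m$. Hence there are at most $4^n$ choices for $(\beta,\nu)$. There are at most $4^n$ choices for the sets $D$ and $Y$, and at most $n^{n - |D| + |Y|}$ choices for the restrictions of $\pi$ and $\rho$. By Lemma~\ref{Lem:erase},
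\[ \log |\FF_n| \: \leq \: \left( 2 - \frac{\epsilon^2}{2000} + o(1) \right) n \log n. \]
On the other hand, Lemma~\ref{Lem:family} gives $\log |\FF_n| \geq (2 - o(1)) \, n \log n$. This is a contradiction.
\end{proof}

The two cases now combine to give our main results.

\begin{proof}[Proof of Theorem~\ref{Thm:nondegenerate}]
A non-degenerate solution that is not large has a non-trivial entry that moves at most $\epsilon n$ points. By the cyclic symmetry and Proposition~\ref{Prop:small}, there are $O((n!)^2/n^2)$ such solutions. The large solutions are bounded by Proposition~\ref{Prop:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
A subgroup $H \subset \Gamma$ contains $N_c$ if and only if $c$ acts trivially on $\Gamma/H$, and similarly for $a$ and $b$. Thus the index $n$ subgroups that contain none of $N_a, N_b, N_c$ arise from transitive non-degenerate solutions, each subgroup from $(n-1)!$ of them. By Theorem~\ref{Thm:nondegenerate}, there are $O(n!/n)$ such subgroups.

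Each of $N_a, N_b, N_c$ lies in exactly $s_n(F_2)$ subgroups of index $n$. Any two of them lie in exactly one common subgroup of index $n$, because killing two meridians leaves $\ZZ$. Therefore,
\[ s_n(\Gamma) = 3 \, s_n(F_2) + O(n!/n). \]
Both assertions now follow from \eqref{Eqn:hall} and \eqref{Eqn:dixon}.
\end{proof}

\section{Random covers and cocompact lattices}\label{Sec:applications}

It remains to derive the two corollaries from the introduction. We give the set of subgroups of $\Gamma$ the topology of pointwise convergence of indicator functions. Convergence of random subgroups means weak convergence of their laws.

\begin{proof}[Proof of Corollary~\ref{Cor:random}]
By the proof of Theorem~\ref{Thm:main}, the subgroup $H_n$ contains exactly one of $N_a, N_b, N_c$ with probability $1 - O(1/n^2)$. By symmetry, the three outcomes are equally likely. Conditioned on $H_n \supset N_c$, the quotient $H_n / N_c$ is a uniformly random subgroup of index $n$ in $F_2$. It is free of rank $n+1$, hence $b_1(M_n) \geq n+1$.

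A given non-trivial word in two independent random permutations fixes the point $1$ with probability tending to $0$; see Nica \cite{nica}. By \eqref{Eqn:dixon}, the same holds for a random transitive pair. Thus, conditioned on $H_n \supset N_c$, a given element of $\Gamma \setminus N_c$ lies in $H_n$ with probability tending to $0$. This identifies the limiting law.

Finally, fix a small ball in $M$. Each point of this ball is the basepoint of three meridian loops of uniformly bounded length, one for each ring. If $H_n$ contains one of $N_a, N_b, N_c$, then every lift of the corresponding loop to $M_n$ is closed. Hence the injectivity radius is uniformly bounded on the preimage of the ball, which has a fixed positive fraction of the volume of $M_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:lattices}]
Let $\OO_m$ be the closed orbifold obtained by filling the first two cusps of $M$ along $m$ times the longitude, and the third cusp along $m$ times the meridian. Its fundamental group is
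\[ \Lambda_m = \Gamma \, / \, \langle\langle u^m, v^m, c^m \rangle\rangle. \]
For all large $m$, the hyperbolic Dehn surgery theorem \cite{dunbar-meyerhoff, thurston} says that $\OO_m$ is hyperbolic, with three singular geodesics of order $m$. Thus $\Lambda_m$ is a cocompact lattice. Its invariant trace field is a number field that contains $\cos(2\pi/m)$, and is a commensurability invariant \cite{maclachlan-reid}. Hence the $\Lambda_m$ fall into infinitely many commensurability classes.

Fix $m$. The homomorphisms $\Lambda_m \to S_n$ are the solutions that satisfy $u^m = v^m = c^m = 1$. These include all triples with $c = 1$. A random permutation satisfies $c^m = 1$ with probability at most $m/n$, since the length of the cycle through a given point is uniformly distributed. Hence $O((n!)^2/n)$ of our homomorphisms have $a = 1$ or $b = 1$. All the remaining ones are non-degenerate. By Theorem~\ref{Thm:nondegenerate},
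\[ t_n(\Lambda_m) = t_n(F_2) + O\big( (n!)^2/n \big), \]
and we conclude from \eqref{Eqn:hall} and \eqref{Eqn:dixon} that $s_n(\Lambda_m) \sim n \cdot n!$.
\end{proof}

\end{document}
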